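\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{res}{Result}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Olg}{\mathscr O}
\newcommand{\Cat}{\mathscr C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Nn}{\mathcal N}
\newcommand{\tM}{\widetilde M}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\T}{^{\mathrm T}}
\newcommand{\op}{^{\mathrm{op}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

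\begin{document}
\title{Von Neumann rigidity for quantum symmetries of Hadamard matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum automorphism groups of Hadamard matrices of a given size all have the same representation category. We prove that their von Neumann algebras behave in the opposite way. For sizes $N\equiv4\pmod 8$, $N\ge12$, the $\mathrm{II}_1$ factor $L^\infty(\Aut^+H)$ determines $H$ up to equivalence and transposition. It has trivial fundamental group and finite outer automorphism group.
\end{abstract}

\maketitle
\section*{Introduction}

Gromada \cite{Gro} attached a compact quantum group $\Aut^+H$ to every real Hadamard matrix $H$. He proved that its representation category depends only on the size of $H$. As a consequence, Hadamard matrices of equal size are quantum isomorphic, and so are their Hadamard graphs. The statement on graphs was found independently by Chan and Martin \cite{CM}, and complex matrices are treated in \cite{BGHP}. Gromada asked what the structure of these quantum groups is, and how this large family of monoidally equivalent quantum groups can be described \cite[Section~7]{Gro}.

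We study them through their von Neumann algebras $L^\infty(\Aut^+H)$. This algebra comes without generators and without a comultiplication. Recovering $H$ from it is a quantum version of Connes' rigidity problem for group factors. We solve this problem for all sizes that are not divisible by eight.

\begin{res}[Theorem~\ref{T.main}]\label{res.1}
Let $H$ and $H'$ be Hadamard matrices whose sizes are at least $12$ and congruent to $4$ modulo $8$. Their algebras are $\mathrm{II}_1$ factors, and for $t>0$ we have
$$L^\infty(\Aut^+H)\simeq L^\infty(\Aut^+H')^t$$
if and only if $t=1$ and $H'$ is equivalent to $H$ or to $H\T$.
\end{res}

Here $M^t$ is the amplification of $M$ by $t$. So, in these sizes, the factor is a complete invariant of the Hadamard graph, while the representation category sees only the number of vertices. For example, the $487$ Hadamard matrices of size $28$ \cite{Kim} give at least $244$ different factors within a single monoidal equivalence class.

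\begin{res}[Corollary~\ref{C.out}]
For $H$ as above, $L^\infty(\Aut^+H)$ has trivial fundamental group and finite outer automorphism group.
\end{res}

The proof rests on a description of $\Aut^+H$. Up to index two, it is a twisted product of two copies of the quantum permutation group $S_N^+$, one permuting the rows and the other the columns. The twist is the biunitary that defines Jones' subfactor of $H$. Bisch and Nicoara \cite{BN} recently proved that this subfactor has Temperley--Lieb standard invariant in the sizes we consider, and their theorem is our only use of the congruence condition. It allows us to think of the dual of $\Aut^+H$ as an irreducible lattice in a product of two rank one groups. We show that every isomorphism of the factors is unitarily conjugate to one that matches the two copies of $L^\infty(S_N^+)$, and that it then permutes their generators.

Let us mention the closest earlier work. Drimbe, Hoff and Ioana \cite{DHI} proved primeness for factors of classical irreducible lattices in products of rank one Lie groups. Donvil and Vaes \cite{DV} proved W*-superrigidity for a family of co-induced discrete quantum groups. Our Proposition~\ref{P.AO} adapts the method of Ozawa \cite{Oza} and Ozawa--Popa \cite{OP} to subalgebras that commute only up to a twist, and it uses weak amenability in the spirit of \cite{PV}. Subalgebras are compared by Popa's method of intertwining by bimodules \cite{Pop}.

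Section~\ref{sec.prelim} collects the results we quote. Section~\ref{sec.product} describes the twisted product. The analytic tools are in Section~\ref{sec.frames}, and we apply them to bimodules in Section~\ref{sec.bimod}. The main theorem is proved in Section~\ref{sec.main}, and Section~\ref{sec.conclusion} lists what remains open.

\section{Preliminaries}\label{sec.prelim}

All Hadamard matrices are real and of size $N\equiv4\pmod8$, $N\ge12$. Tracial states are denoted by $\tau$.

\subsection{The quantum permutation group}

Let $v=(v_{ij})$ be the magic unitary generating $\Olg(S_N^+)$ and put $S=L^\infty(S_N^+)$. The irreducible representations $v^k$, $k\in\N_0$, have the fusion rules of $SO_3$. The category $\Rep S_N^+$ is the integer spin part of $\Rep SU_q(2)$ with $q+q^{-1}=\sqrt N$ \cite{Ban99}. We write $d_k$ for the quantum dimension of spin $k\in\frac12\N_0$, so $d_{1/2}=\sqrt N$ and $d_1=N-1$. For integer $k>0$, the character $\chi_k\in S$ of $v^k$ has norm $2k+1<d_k$.

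Let $S_k$ be the span of the entries of $v^k$ and $\Pi_k$ the projection of $L^2(S)$ onto $S_k$. We write $v^1$ in a real orthonormal basis of $V=(1,\dots,1)^\perp$ and put $d=(N-1)^2$. The elements $v_\alpha=\sqrt{N-1}\,v^1_{ij}$, $\alpha=(i,j)$, are self-adjoint. They form an orthonormal basis of $S_1$, generate $S$, and satisfy $\sum_\alpha v_\alpha^2=d$.

Denote by $C_r\subset S$ the reduced C*-algebra. We need three known facts.
\begin{itemize}
\item[(S1)] $S$ is a non-injective $\mathrm{II}_1$ factor \cite{Bra}.
\item[(S2)] There is a unital completely positive map $\Theta\colon C_r\otimes_{\min}C_r\op\to\mathbb B(L^2(S))$ such that $\Theta(x\otimes y\op)-xy\op$ is always compact \cite{Iso}.
\item[(S3)] There are normal finite rank maps $\varphi_i\colon S\to\Olg(S_N^+)$ with $\sup_i\|\varphi_i\|_{\rm cb}<\infty$ that act on each $S_k$ by a scalar tending to $1$ \cite{DFY}.
\end{itemize}

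An \emph{orthogonal matrix on} a Hilbert space $\K$ is a finite unitary matrix whose entries are self-adjoint operators on $\K$. Its transpose is orthogonal too. So is the product of two orthogonal matrices with mutually commuting entries.

\subsection{The biunitary of a Hadamard matrix}

Define an operator $R$ on $\C^N\otimes\C^N$ by
$$R_{ia,jb}=\tfrac1NH_{ia}H_{ja}H_{ib}H_{jb}.$$
It is real and symmetric, and $R^2=1$. It is a magic unitary as a matrix in $i,j$ and also as a matrix in $a,b$. In particular, $\pi(v_{ab})=(R_{ia,jb})_{i,j}$ defines a $*$-representation of $\Olg(S_N^+)$. Since $R$ is magic in $i,j$, every morphism $v^{\otimes k}\to v^{\otimes l}$ intertwines $\pi^{\otimes k}$ and $\pi^{\otimes l}$. This gives a unitary tensor functor $v^k\mapsto\pi_k$ from $\Rep S_N^+$ to the finite-dimensional $*$-representations of $\Olg(S_N^+)$.

The intertwiners between the $\pi^{\otimes k}$ form the standard invariant of the subfactor of $H$, or of $H\T$ depending on conventions; see \cite[Section~2.11]{Jon} and \cite[Chapter~14]{Ban19}. Hence the theorem of Bisch and Nicoara reads as follows.

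\begin{thm}[\cite{BN}]\label{T.BN}
The functor $v^k\mapsto\pi_k$ is fully faithful. That is, the $\pi_k$ are irreducible and mutually inequivalent.
\end{thm}

\subsection{Bimodules and module categories}\label{secc.modules}

Let $C$, $D$ be $\mathrm{II}_1$ factors. A $C$-$D$-bimodule is \emph{right-finite} if its dimension over $D$ is finite, and \emph{finite} if both dimensions are finite. It is \emph{invertible} if the two actions are each other's commutants. Invertible bimodules of right dimension $t$ correspond to isomorphisms $C\to D^t$ up to unitary conjugacy. We write $\dim X$ for the categorical dimension of a finite bimodule. For irreducible $X$, this is the geometric mean of the left and right dimensions.

Suppose that $D\subset M$, that $C$ acts on a right $M$-module of finite dimension, and that $X$ is a right-finite $C$-$D$-subbimodule of it. Then $X$ has a finite Pimsner--Popa basis $(\xi_i)$ over $D$. The $L^1$-operator $\sum_i\xi_i\xi_i^*$ commutes with $C$. If $C$ has trivial relative commutant, this operator is a scalar, so the $\xi_i$ are bounded.

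Put $\Cat=\Rep(S_N^+\times S_N^+)$. It is the full subcategory of $\Rep(SU_q(2)\times SU_q(2))$ with simple objects $(k,l)$, $k,l\in\N_0$. The larger category is torsion-free \cite{Voi,AD}: each of its connected Q-systems is isomorphic to $\bar Y\otimes Y$ for a simple object $Y=(a,b)$, where $a,b\in\frac12\N_0$.

We use this in the following way. Suppose that $\Cat$ is realized as a full subcategory of $D$-$D$-bimodules, and let $X$ be an irreducible finite $C$-$D$-bimodule. The part of $\bar X\otimes_CX$ lying in $\Cat$ is a connected Q-system, so it equals $\bar Y\otimes Y$ for some simple $Y$. The right $\Cat$-module category generated by $X$ is then equivalent to the one generated by $Y$. Thus its simple objects can be labelled $X_{a,b}$, where $(a,b)$ runs through one class modulo $\mathbb Z^2$. They obey the fusion rules of $SU_2\times SU_2$, and $\dim X_{a,b}$ is proportional to $d_ad_b$. We call $X$ \emph{odd} if neither $a$ nor $b$ is an integer.

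\section{Structure of $\Aut^+H$}\label{sec.product}

\subsection{Rows and columns}

A matrix is \emph{cubic} if it is unitary, its entries are self-adjoint, and distinct entries of any row or column have product zero. By definition \cite{Gro}, $\Olg(\Aut^+H)$ is the universal $*$-algebra generated by cubic matrices $p$ and $q$ with $Hq=pH$. Transposing $H$ exchanges $p$ and $q$, so everything below is symmetric in rows and columns.

The matrices $P=(p_{ij}^2)$ and $Q=(q_{ab}^2)$ are magic. The elements $s_{ib}=(Hq)_{ib}=(pH)_{ib}$ are self-adjoint unitaries that generate the algebra, and
\begin{equation}\label{eq.ss}
s_{ib}s_{kb}=\sum_aH_{ia}H_{ka}Q_{ab},\qquad s_{ib}s_{ic}=\sum_jH_{jb}H_{jc}P_{ij}.
\end{equation}

\begin{lem}\label{L.rel}
In leg notation, $Q_2P_1=RP_1Q_2R$. Moreover, the characters satisfy $\chi_q^2=\chi_Q\chi_P$.
\end{lem}
\begin{proof}
Expand $s_{ib}s_{kc}=(s_{ib}s_{kb})(s_{kb}s_{kc})=(s_{ib}s_{ic})(s_{ic}s_{kc})$ using \eqref{eq.ss}. Multiply by $H_{ia}H_{ka}H_{lb}H_{lc}/N^2$ and sum over $i$ and $b$. The result is
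$$\sum_{j,b}Q_{ab}P_{kj}R_{jb,lc}=\sum_{i,b}R_{ka,ib}P_{il}Q_{bc},$$
that is, $Q_2P_1R=RP_1Q_2$. For the second claim, square $\chi_q=\frac1N\sum_{i,b}H_{ib}s_{ib}$ and use the first of the two expansions.
\end{proof}

For $E,F\in\{R,1\}$, let $\Olg(E,F)$ be the universal $*$-algebra generated by magic unitaries $P,Q$ with $Q_2P_1=EP_1Q_2F$. Since $R$ is magic in each leg, it extends to a unitary bicharacter of the dual of $S_N^+$. It therefore defines a unitary $2$-cocycle on the dual of $S_N^+\times S_N^+$, and the $\Olg(E,F)$ are the corresponding one-sided and two-sided twists of $\Olg(1,1)=\Olg(S_N^+\times S_N^+)$. The standard theory of such twists \cite{DT,BDV,NT} gives the following.
\begin{itemize}
\item Multiplication in either order identifies $\Olg(S_N^+)\otimes\Olg(S_N^+)$ with $\Olg(E,F)$ as a vector space.
\item The product of the two Haar states is a faithful state on $\Olg(E,F)$. It is a trace, as the quantum groups on both sides are of Kac type.
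\item The usual comultiplication formulas for $P$ and $Q$ define trace-preserving $*$-homomorphisms $\Olg(E,G)\to\Olg(E,F)\otimes\Olg(F,G)$.
\item $\Olg(R,R)$ defines a compact quantum group with the fusion rules of $S_N^+\times S_N^+$.
\end{itemize}

\begin{prop}\label{P.even}
The algebra $\Olg(R,R)$ is the even part of $\Olg(\Aut^+H)$ with respect to the grading $q\mapsto-q$.
\end{prop}
\begin{proof}
By Lemma~\ref{L.rel} and its proof, $\Olg(R,R)$ maps onto the even part as a Hopf $*$-algebra. The $k$-th moment of $\chi_Q\chi_P$ in $\Olg(R,R)$ is the square of the $k$-th Catalan number. By \cite[Section~3]{Gro}, the $k$-th moment of $\chi_q^2$ is the same. So no representation acquires new fixed vectors in the quotient. The map therefore preserves the Haar states and is injective.
\end{proof}

\subsection{The von Neumann algebras}

We write $\tM=L^\infty(\Aut^+H)$ and denote its even part by $M$. Thus $\tM=M\oplus Ms$ with $s=s_{11}$. The \emph{row algebra} $A\subset M$ is generated by $P$ and the \emph{column algebra} $B\subset M$ by $Q$. Both are copies of $S$. We write $A_k,P^k,P_\alpha$ and $B_k,Q^k,Q_\alpha$ for the copies of $S_k,v^k,v_\alpha$. Multiplication in either order identifies $L^2(M)$ with $L^2(A)\otimes L^2(B)$.

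Iterating Lemma~\ref{L.rel} and using real bases, we get
\begin{equation}\label{eq.QP}
Q_{ab}P^k_{ij}=\sum_{c,e,m,n}\pi_k(v_{ac})_{im}\,\pi_k(v_{be})_{jn}\,P^k_{mn}Q_{ce}.
\end{equation}

The twist can be moved into a coefficient algebra.

\begin{lem}\label{L.Phi}
There are a tracial von Neumann algebra $L$ and a trace-preserving embedding $\Phi\colon M\to L\vt S\vt S$ with $\Phi(A_kB_l)\subset L\otimes S_k\otimes S_l$, such that $L^2(L\vt S\vt S)\simeq L^2(M)\otimes L^2(L)$ as $M$-$L$-bimodules.
\end{lem}
\begin{proof}
Take the double comultiplication $\Olg(R,R)\to\Olg(R,1)\otimes\Olg(1,1)\otimes\Olg(1,R)$, and let $L$ be generated by the two outer legs. The expectation of $\Phi(x)$ onto $L$ is $\tau(x)$, so $x\otimes y\mapsto\Phi(x)y$ is an isometry. For $w=P^k_1Q^l_2$, the matrix $\Phi(w)$ is the product of the three copies of $w$. The outer two copies and their transposes are invertible. Hence the entries of the middle copy lie in the span of $\Phi(M)L$, and the isometry is onto.
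\end{proof}

The odd part of $\tM$ exchanges rows and columns up to finite index.

\begin{lem}\label{L.W}
The closed spans of the sets $s_{ib}A$ and of the sets $Bs_{ib}$ coincide. They form a $B$-$A$-bimodule $W\subset L^2(Ms)$ that contains $s$ and has left and right dimension $N$.
\end{lem}
\begin{proof}
We have $s_{ib}=s_{i1}(s_{i1}s_{ib})\in s_{i1}A$. By \eqref{eq.ss}, the $N$ elements $s_{i1}$ are orthonormal over $A$. The first span is invariant under $B$, because $Q_{ab}s_{j1}=H_{ja}q_{ab}(s_{jb}s_{j1})$ and $q_{ab}$ is a linear combination of the $s_{ib}$. The symmetric statements hold for the second span, so each contains the other.
\end{proof}

\section{Frames}\label{sec.frames}

The algebras $A$ and $B$ do not commute. The following notion replaces commuting unitaries.

\begin{defn}
Let $\Nn$ be a tracial von Neumann algebra, $f\in\Nn$ a non-zero projection, and $(a_\alpha)$ a finite family of self-adjoint elements of $f\Nn f$. Let $\K$ be a Hilbert space with orthonormal basis $(\delta_i)$. A \emph{frame} for $(a_\alpha)$ is a vector $y=\sum_i\delta_i\otimes y_i$ with $y_i\in f\Nn f$ such that
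$$\sum_iy_iy_i^*=\sum_iy_i^*y_i=f,\qquad a_\alpha y=\sum_\beta T_{\alpha\beta}\,y\,a_\beta$$
for some orthogonal matrix $T$ on $\K$.
\end{defn}

The product $\sum_{i,j}\delta_i\otimes\delta_j\otimes y_iz_j$ of two frames $y,z$ is again a frame. By \eqref{eq.QP} with $k=1$, the vector $d^{-1/2}\sum_\beta\delta_\beta\otimes P_\beta$ is a frame for $(Q_\alpha)$. The same holds with $P$ and $Q$ exchanged.

\begin{prop}\label{P.AO}
Let $\Nn=L\vt S^{\vt m}$ with $L$ tracial and $m\in\{1,2\}$. Let $y_n$ be frames for $(a_\alpha)$ such that $\Pi_ky_n\to0$ for every $k$ on each of the $m$ legs. Then there is a state on $L\vt\mathbb B(L^2(S)^{\otimes m})$ that equals $\tau(f\,\cdot)/\tau(f)$ on $\Nn$ and is central for the von Neumann algebra generated by the $a_\alpha$.
\end{prop}
\begin{proof}
Let $\K_n$ and $T^n$ belong to $y_n$ and put $\mathcal D=\prod_n\mathbb B(\K_n)$. The algebraic tensor product $\mathcal D\odot\Nn\odot\Nn\op$ acts on each $\K_n\otimes L^2(\Nn)$. Define a positive unital functional on it by
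$$\Omega(x)=\lim_{n\to\omega}\langle xy_n,y_n\rangle/\tau(f),$$
where $\omega$ is a free ultrafilter. The same algebra acts on
$$\mathcal L=\Big(\bigoplus\nolimits_n\K_n\Big)\otimes L^2(L)\otimes L^2(S)^{\otimes m}\otimes L^2(S)^{\otimes m},$$
where $\Nn$ uses the first copy of $L^2(S)^{\otimes m}$ and $\Nn\op$ uses the second. Let $\|x\|$ be the norm in this representation.

Suppose that all $S$-legs of $x$ lie in $\Olg(S_N^+)$. By (S2), the action of $x$ on $y_n$ differs from that of $(\id\otimes\Theta^{\otimes m})(x)$ by a finite sum of elementary tensors, each of which is compact on some leg. These send $y_n$ to a null sequence. Hence $|\Omega(x)|\le\|x\|$.

For general $x$, apply the maps $\varphi_i$ from (S3) on all $S$-legs. We get elements $x_i$ of the previous kind with $\|x_i\|\le\kappa\|x\|$, where $\kappa$ is a constant. For $z\in\Nn$ we have $\|zy_n\|,\|y_nz\|\le\|z\|_2$, so $\Omega(x_i)\to\Omega(x)$. Thus $\Omega$ is bounded, and it extends to a state on $\mathbb B(\mathcal L)$.

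The operator $b_\alpha=\sum_\beta(T^n_{\alpha\beta})_n\otimes a_\beta\op$ is self-adjoint and satisfies $\Omega((a_\alpha-b_\alpha)^2)=0$. It commutes with every $z\in L\vt\mathbb B(L^2(S)^{\otimes m})$, where we use the first copy. So
$$\Omega(a_\alpha z)=\Omega(b_\alpha z)=\Omega(zb_\alpha)=\Omega(za_\alpha).$$
Since $\Omega$ is normal on $\Nn$, the Cauchy--Schwarz inequality extends this to the generated von Neumann algebra.
\end{proof}

\begin{prop}\label{P.scalar}
Let $y\in\K\otimes L^2(S)$ satisfy $v_\alpha y=\sum_\beta T_{\alpha\beta}\,y\,v_\beta$ for an orthogonal matrix $T$. Then $y\in\K\otimes\C1$.
\end{prop}
\begin{proof}
Assume $\|y\|=1$. The last displayed computation in the previous proof shows that the $v_\alpha$ centralize the normal state $x\mapsto\langle xy,y\rangle$. By (S1), this state is $\tau$. The same holds for right multiplication, because $yv_\beta=\sum_\alpha T_{\alpha\beta}v_\alpha y$. So $y$ is a frame. Put $\psi(k)=\|\Pi_ky\|^2$.

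Apply the double comultiplication $\Delta^{(2)}$ to $y$, and regard the two outer legs as a part of the coefficient space. Call the resulting vector $\tilde y$. We have $\Delta^{(2)}(v_\alpha)=\sum_\beta g_{\alpha\beta}\otimes v_\beta$ for an orthogonal matrix $g$ over the outer legs. Let $g^{\rm l}$ and $g^{\rm r}$ be its actions by left and right multiplication. Then $\tilde y$ is a frame with the matrix $(g^{\rm l})\T Tg^{\rm r}$.

By the Schur orthogonality relations, $\tilde y=\sum_{k,i,j}\eta^k_{ij}\otimes v^k_{ij}$, where the vectors $\eta^k_{ij}$ are mutually orthogonal and $\|\eta^k_{ij}\|^2=\psi(k)/d_k$. Consequently, the $n$-fold product of this frame satisfies
$$\|\Pi_l\tilde y^{\,n}\|^2=d_l\,\tau(\chi_lz^n),\qquad z=\sum_k\psi(k)\chi_k/d_k.$$
If $\psi(0)<1$, then $\|z\|<1$ and these numbers tend to zero. Proposition~\ref{P.AO} with $L=\C$ and $m=1$ then gives a hypertrace for $S$, which contradicts (S1).
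\end{proof}

\begin{cor}\label{C.scalar}
Let $T$, $T'$ be orthogonal matrices on $\K$, $\K'$. Suppose that $y\in\mathbb B(\K,\K')\vt S$ satisfies $(\Tr\otimes\tau)(y^*y)<\infty$ and
$$\Big(\sum_\beta T'_{\alpha\beta}\otimes v_\beta\Big)y=y\Big(\sum_\beta T_{\alpha\beta}\otimes v_\beta\Big)\quad\text{for all }\alpha.$$
Then $y\in\mathbb B(\K,\K')\otimes\C1$.
\end{cor}
\begin{proof}
Let $T'$ act from the left and $T$ from the right on the Hilbert--Schmidt operators $\K\to\K'$. This gives orthogonal matrices $T^{\rm l}$, $T^{\rm r}$ with mutually commuting entries. Apply Proposition~\ref{P.scalar} with the matrix $(T^{\rm l})\T T^{\rm r}$.
\end{proof}

\section{Bimodules over the row and column algebras}\label{sec.bimod}

\subsection{The inclusion $B\subset M$}

Let $\rho,\sigma$ be finite-dimensional $*$-representations of $\Olg(S_N^+)$. The formula
$$Q_{ab}\mapsto\sum_{c,e}\rho(v_{ac})\otimes\sigma(v_{be})\otimes Q_{ce}$$
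defines a trace-preserving embedding of $B$ into matrices over $B$. Denote the associated $B$-$B$-bimodule by $Z(\rho,\sigma)$. Composing two such embeddings corresponds to tensoring the representations.

\begin{prop}\label{P.Z}
The assignment $(k,l)\mapsto Z(\pi_k,\pi_l)$ realizes $\Cat$ as a full subcategory $\Cat_B$ of $B$-$B$-bimodules. We have $L^2(M)=\bigoplus_kZ_k$, where $Z_k=\overline{A_kB}$ is the object $(k,k)$. Consequently, $B\subset M$ is an irreducible subfactor, and $B$ has no proper extension of finite index inside $M$.
\end{prop}
\begin{proof}
By Corollary~\ref{C.scalar}, a morphism $Z(\rho,\sigma)\to Z(\rho',\sigma')$ is a scalar matrix. It intertwines $\rho\otimes\sigma$ and $\rho'\otimes\sigma'$ on the elements $v^1_{ac}\otimes v^1_{be}$. These elements generate $\Olg(S_N^+)\otimes\Olg(S_N^+)$, since $(1,1)\otimes(1,1)$ contains $(1,0)$ and $(0,1)$. So the morphism space is $\Mor(\rho,\rho')\otimes\Mor(\sigma,\sigma')$, and the first claim follows from Theorem~\ref{T.BN}.

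The second claim is \eqref{eq.QP}. The trivial bimodule occurs just once, which gives irreducibility. An intermediate algebra of finite index over $B$ is a sum of finitely many $Z_k$. If it contained $A_k$ with $k>0$, it would contain every $A_{nk}$.
\end{proof}

The same statements hold for $A$, and we get a category $\Cat_A$.

\subsection{Comparing two Hadamard matrices}

From now on, $H'$ is a second Hadamard matrix, of size $N'$. A prime marks the objects attached to $H'$ and never denotes a commutant.

Let $\E$ be an $M$-$M'$-bimodule of finite right dimension. For $C\in\{A,B\}$ and $D\in\{A',B'\}$, let $\E(C,D)$ be the closed span of the right-finite $C$-$D$-subbimodules of $\E$. By Proposition~\ref{P.Z}, the algebras $M$ and $M'$ are spanned by finite bimodules over $C$ and $D$, respectively. Hence $\E(C,D)$ is an $M$-$M'$-subbimodule.

\begin{prop}\label{P.dich}
We have $\E=\E(C,A')\oplus\E(C,B')$.
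\end{prop}
\begin{proof}
By symmetry, we may take $C=B$.

We first prove orthogonality. Let $X$ be a right-finite $B$-$A'$-subbimodule with basis $(\xi_i)$, and $Y$ a right-finite $B$-$B'$-subbimodule with basis $(\eta_j)$. Denote by $e_X$, $e_Y$, $e_{A'}$, $e_{B'}$ the projections onto $X$, $Y$, $L^2(A')$, $L^2(B')$. Let $r$ be the spectral projection of $\sum_i\xi_i\xi_i^*$ for an interval $[0,\lambda]$. Then $r$ commutes with $B$ and $\xi_i^*r\eta_j\in L^2(M')$.

Since $L^2(M')=L^2(A')\otimes L^2(B')$, the operator $e_{A'}\zeta e_{B'}$ is Hilbert--Schmidt for every $\zeta\in L^2(M')$. So $e_Xre_Y$ is compact. It commutes with the diffuse algebra $B$, so it vanishes. Letting $\lambda\to\infty$ gives $X\perp Y$.

Now suppose that the orthogonal complement of the sum is non-zero. It has the form $f(\C^n\otimes L^2(M'))$ for an embedding $\theta\colon M\to f(M_n(\C)\otimes M')f$. The vector $y=d^{-1/2}\sum_\beta\delta_\beta\otimes\theta(Q_\beta)$ and its powers $y^r$ are frames for $(\theta(P_\alpha))$.

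Let $\langle M',e_{B'}\rangle$ be the basic construction with its trace $\Tr$. On the $L^2$-space of $f(M_n(\C)\otimes\langle M',e_{B'}\rangle)f$, consider the self-adjoint contraction
$$\Psi(z)=\frac1d\sum_\beta\theta(Q_\beta)z\theta(Q_\beta).$$
We have $\langle z-\Psi(z),z\rangle=\frac1{2d}\sum_\beta\|[\theta(Q_\beta),z]\|_2^2$. A non-zero fixed vector $z$ would thus commute with $\theta(B)$, and a spectral projection of $|z|$ would give a non-zero right-finite $B$-$B'$-subbimodule. There is none. So the Ces\`aro means of the powers of $\Psi$ tend to zero strongly.

Let $e_k$ be the projection onto $\overline{A'_kB'}$. It has finite trace. With $z_k=f(1\otimes e_k)f$, the number $\|(1\otimes e_k)y^r\|^2$ is a fixed multiple of $\Tr(\Psi^r(z_0)z_k)$. Hence it tends to zero in the Ces\`aro sense. The same argument applies with $A'$ and $B'$ exchanged. Along a common subsequence, all these non-negative numbers tend to zero.

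Apply the embedding $\Phi$ of Lemma~\ref{L.Phi} for $M'$. Along this subsequence, the frames $\Phi(y^r)$ satisfy the assumptions of Proposition~\ref{P.AO} with $m=2$. We obtain a state on $M_n(\C)\otimes L\vt\mathbb B(L^2(S')^{\otimes2})$ that is central for $\Phi(\theta(A))$ and extends its trace. By the last claim of Lemma~\ref{L.Phi}, this algebra contains $M_n(\C)\otimes\mathbb B(L^2(M'))$, with $M'$ acting in the standard way. So $\theta(A)$ has a hypertrace, contradicting (S1).
\end{proof}

Suppose that $\E$ is even an $\tM$-$\tM'$-bimodule. Multiplication by $W$, by $W'$ and by their adjoints preserves right-finiteness. Therefore
\begin{equation}\label{eq.flip}
s\,\E(A,D)=\E(B,D),\qquad\E(C,A')\,s'=\E(C,B').
\end{equation}

\begin{cor}\label{C.factor}
The space $L^2(M)$ contains no non-zero right-finite $B$-$A$- or $A$-$B$-subbimodule. The algebra $\tM$ is a $\mathrm{II}_1$ factor, and $A$, $B$ are irreducible in it.
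\end{cor}
\begin{proof}
Take $H'=H$ and $\E=L^2(\tM)$. We have $L^2(M)\subset\E(B,B)$, so $L^2(Ms)\subset\E(B,A)$ by \eqref{eq.flip}. By Proposition~\ref{P.dich}, both inclusions are equalities. In particular, $L^2(Ms)$ has no non-zero $B$-central vector. The rest follows from Proposition~\ref{P.Z} and symmetry.
\end{proof}

\section{Isomorphisms of the factors}\label{sec.main}

Fix an isomorphism $\theta\colon\tM\to(\tM')^t$ and let $\E$ be the corresponding invertible bimodule.

\subsection{Locating the row and column algebras}

\begin{lem}\label{L.even}
Put $\F=\E(B,B')$. Then $\E(A,A')=\F$ and $\E(A,B')=\E(B,A')=\F s'$. Both $\F$ and $\F s'$ are invertible $M$-$M'$-bimodules of right dimension $t$. Every $\E(C,D)$ contains an irreducible finite $C$-$D$-subbimodule.
\end{lem}
\begin{proof}
By Proposition~\ref{P.dich} and \eqref{eq.flip}, we have $\E=\F\oplus\F s'=\F\otimes_{M'}L^2(\tM')$. So $\theta(M)\subset(M')^t$ after a unitary conjugation. Both have index two in $(\tM')^t$, so they are equal, and $\F$ and $\F s'$ are invertible.

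These two bimodules are inequivalent by Proposition~\ref{P.dich}. Hence they are the only non-trivial $M$-$M'$-subbimodules of $\E$. The space $\F$ is not invariant under $\tM$, since $M'$ is irreducible in $\tM'$. Thus $s\F=\F s'$, and \eqref{eq.flip} gives the stated equalities.

The same reasoning applies to the conjugate bimodule $\bar\E$. So the conjugate of $\E(C,D)$ equals $\bar\E(D,C_1)$ for some $C_1\in\{A,B\}$. Identify $M$ with $(M')^t$ by means of $\E(C,D)$. Then $L^2(M)$ is spanned by right-finite $C$-$D^t$-bimodules, and also by right-finite $D^t$-$C_1$-bimodules. All of them have bounded bases, and their products are right-finite $C$-$C_1$-bimodules. Corollary~\ref{C.factor} forces $C_1=C$.

So $\E(C,D)$ is spanned by right-finite and also by left-finite $C$-$D$-subbimodules. Choose one of each kind so that they are not orthogonal. The polar decomposition of the product of their projections gives a non-zero finite subbimodule.
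\end{proof}

In what follows, \emph{odd} has the meaning of Section~\ref{secc.modules} with respect to $\Cat_D$.

\begin{lem}\label{L.loc}
Suppose that $\E(C,D)$ contains an irreducible finite $C$-$D$-subbimodule $X$ that is not odd. Then $\E(C,D)\simeq Y\otimes_DL^2(M')$ as $C$-$M'$-bimodules for some invertible $C$-$D$-bimodule $Y$.
\end{lem}
\begin{proof}
Write $X=X_{a,b}$ and suppose that $b$ is an integer; the other case is symmetric. Put $I(X)=X\otimes_DL^2(M')$. For finite $C$-$D$-bimodules $X_1,X_2$, Frobenius reciprocity and Proposition~\ref{P.Z} give
$$\Mor(I(X_1),I(X_2))\simeq\bigoplus_k\Mor(X_1,X_2\otimes(k,k)).$$
It follows that the $I(X_{c,0})$ are irreducible and mutually inequivalent. It also follows that $I(X_{c,0})$ occurs in $I(X_{a,b})$ exactly once for each $c=|a-b|,\dots,a+b$. These $2\min(a,b)+1$ summands exhaust $I(X_{a,b})$, since by the same formula its endomorphism algebra has dimension $2\min(a,b)+1$.

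Now $\E(C,D)$ is irreducible as a $C$-$M'$-bimodule, because $C\subset M$ is irreducible. As $X$ has a bounded basis, multiplication is a non-zero morphism $I(X)\to\E(C,D)$. Hence $\E(C,D)\simeq I(Y)$ for some $Y=X_{c,0}$.

Under the corresponding identification $M=(M')^t$, this says that $C\subset D^t\subset M$, where the first inclusion has finite index. By Proposition~\ref{P.Z}, $C=D^t$. So $Y$ is invertible.
\end{proof}

Odd bimodules do occur, and $W$ is the basic example.

\begin{lem}\label{L.odd}
Every irreducible finite $B$-$A$-subbimodule of $L^2(\tM)$ is odd and has dimension at least $N$. The bimodule $W$ is irreducible. The Q-systems $\bar W\otimes_BW$ and $W\otimes_A\bar W$ lie in $\Cat_A$ and $\Cat_B$, respectively, and both are isomorphic to $(\frac12,\frac12)\otimes(\frac12,\frac12)$.
\end{lem}
\begin{proof}
Take $\E=L^2(\tM)$, so that $\E(B,A)=L^2(Ms)$. Suppose that some irreducible finite subbimodule is not odd. By Lemma~\ref{L.loc}, $L^2(Ms)$ is then a sum of inequivalent irreducible $B$-$A$-bimodules of right dimensions $d_k^2$, $k\in\N_0$. But it contains $W$, whose right dimension $N$ lies strictly between $1$ and $(N-1)^2$. This is a contradiction.

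If $X$ is odd, then $\bar X\otimes X$ contains a Q-system $(a,b)\otimes(a,b)$ with $a,b\ge\frac12$. So $\dim X\ge d_ad_b\ge N$. On the other hand, an irreducible summand of $W$ has dimension at most $N$ by Lemma~\ref{L.W}. Therefore it is all of $W$, we have $a=b=\frac12$, and the Q-system is all of $\bar W\otimes_BW$. The claim on $W\otimes_A\bar W$ follows by symmetry.
\end{proof}

\begin{prop}\label{P.loc}
After possibly replacing $H'$ by its transpose, $\F$ contains an invertible $B$-$B'$-bimodule $X$ and an invertible $A$-$A'$-bimodule $Y$ with
$$\F=X\otimes_{B'}L^2(M')=Y\otimes_{A'}L^2(M').$$
\end{prop}
\begin{proof}
Fix $C\in\{A,B\}$ and an irreducible finite subbimodule $X_0\subset\E(C,B')$. Consider the irreducible summands of all the alternating products $X_0\otimes W'\otimes\bar W'\otimes W'\otimes\cdots$. By Lemma~\ref{L.odd}, $W'\otimes\bar W'$ generates $\Cat_{B'}$ and $\bar W'\otimes W'$ generates $\Cat_{A'}$. So these summands form one indecomposable module category over $\Cat_{B'}$ and one over $\Cat_{A'}$. The latter contains a subbimodule of $X_0W'\subset\E(C,A')$.

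Suppose that both categories consist of odd bimodules. Let $X_1$ be a simple object of smallest dimension in their union. It has the label $(\frac12,\frac12)$. By symmetry, assume that it is a $C$-$B'$-bimodule. Then $X_1$ is a right module over the Q-system $(\frac12,\frac12)\otimes(\frac12,\frac12)\simeq W'\otimes\bar W'$. Hence $X_1\simeq X_2\otimes\bar W'$ for some $X_2\subset X_1\otimes W'$. But $\dim X_2=\dim X_1/N'$, which contradicts the choice of $X_1$.

So Lemma~\ref{L.loc} applies to $\E(C,D)$ for some $D=D_C$. In particular, $\theta(C)$ is unitarily conjugate to $D_C^t$ in $(\tM')^t$. If $D_A=D_B$, then $A$ and $B$ would be unitarily conjugate in $\tM$. This would give a $B$-$A$-subbimodule of $L^2(\tM)$ of dimension one, contrary to Lemma~\ref{L.odd}. So $D_A\neq D_B$. Finally, transposing $H'$ exchanges $A'$ and $B'$.
\end{proof}

So far, the row and column algebras are matched by two unrelated unitaries. We now show that a single unitary suffices.

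\begin{prop}\label{P.sim}
In the situation of Proposition~\ref{P.loc}, we have $N=N'$ and $t=1$. After composing $\theta$ with an inner automorphism, $\theta(A_k)=A'_k$ and $\theta(B_k)=B'_k$ for all $k$.
\end{prop}
\begin{proof}
Since $\F$ and $X$ are invertible, we also have $\F=L^2(M)\otimes_BX$. So $\F=\bigoplus_kZ_kX=\bigoplus_kXZ'_k$ are two decompositions into inequivalent irreducible $B$-$B'$-bimodules. Ordering the summands by dimension, we get $Z_kX=XZ'_k$ and $N=N'$.

Write $\F=X\otimes L^2(A')$, with $A'$ acting from the right on the second leg. Then $XZ'_1=X\otimes A'_1$. The left action of $P_\alpha$ commutes with this right action and maps $X$ into $X\otimes A'_1$. It is therefore of the form
$$\sum_\beta T_{\alpha\beta}\otimes P'_\beta,\qquad T_{\alpha\beta}\in\mathbb B(X).$$
The $T_{\alpha\beta}$ are self-adjoint because $P_\alpha$ is. The $P_\alpha$ restrict to isometries on $X$ with orthogonal ranges that fill $X\otimes A_1'$. So $T$ is an orthogonal matrix.

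The projection onto $Y$ lies in $\mathbb B(X)\vt A'$, has trace $t$, and commutes with the $P_\alpha$. By Corollary~\ref{C.scalar}, it equals $z\otimes1$ for a projection $z$ on $X$. Thus $t=\operatorname{rank}z$ is an integer. The same argument for $\bar\E$ shows that $1/t$ is an integer. So $t=1$.

Conjugate $\theta$ so that $\F=L^2(M')$ and $X=L^2(B')$. Then $\theta(B)=B'$. A unit vector $\xi\in L^2(B')$ spanning the range of $z$ is a basis of $Y$ over $A'$. Hence $\xi\xi^*$ commutes with $\theta(A)$, so $\xi$ is a unitary in $B'$. We have $\theta(A)=\xi A'\xi^*$. After conjugating by $\xi^*$, both $\theta(A)=A'$ and $\theta(B)=B'$ hold.

Finally, $A_k=A\cap Z_k$, and $Z_k$ is determined by its dimension among the irreducible $B$-$B$-subbimodules of $L^2(M)$. So $\theta(A_k)=A'_k$, and $\theta(B_k)=B'_k$ by symmetry.
\end{proof}

\subsection{Recovering the matrix}

\begin{thm}\label{T.main}
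We have $\tM\simeq(\tM')^t$ if and only if $t=1$ and $H'$ is equivalent to $H$ or to $H\T$.
\end{thm}
\begin{proof}
Equivalent or transposed matrices have isomorphic quantum automorphism groups. For the converse, take $\theta$ as in Proposition~\ref{P.sim}.

It restricts to an isomorphism between the copies of $\Olg(S_N^+)$ generated by $P$ and $P'$, and it maps $\operatorname{span}\{P_{ij}\}=A_0\oplus A_1$ onto $\operatorname{span}\{P'_{ij}\}$. The characters of $\Olg(S_N^+)$ are the permutation matrices. They separate the elements of this span, and their convex hull is the polytope of doubly stochastic matrices. The $P_{ij}$ are exactly the affine functions on this polytope that are non-negative, vanish on a facet, and have maximum one. So $\theta$ maps the set $\{P_{ij}\}$ onto $\{P'_{ij}\}$.

Two of the $P_{ij}$ have product zero exactly when they are distinct and lie in a common row or column. Hence $\theta(P)$ equals $gP'h$ or $g(P')\T h$ for some permutation matrices $g,h$. The same holds for $Q$. The assignment $p'\mapsto(p')\T$, $q'\mapsto(q')\T$ preserves the relations and reverses the comultiplication, so it defines an automorphism of $\tM'$. Composing with it if necessary, we may assume that $\theta(P)=gP'h$.

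The operator $R$ preserves $V\otimes V$ and is the identity on its orthogonal complement. Since $\Tr R=N$, its trace on $V\otimes V$ is $1-N$. We restrict the relation of Lemma~\ref{L.rel} to $V\otimes V$, where the entries of $P'_1Q'_2$ are linearly independent.

Suppose that $\theta(Q)=g'(Q')\T h'$. Comparing the image of the relation for $H$ with the relation for $H'$, we find operators $E,F$ on $V\otimes V$ such that
$$E_{ia,kc}F_{le,jb}=R'_{ib,ke}R'_{lc,ja}$$
for all indices. Fix $l,c,j,a$ with $R'_{lc,ja}\ne0$. We see that the restriction of $R'$ is an elementary tensor. Then all $\pi'_1(v^1_{be})$ are multiples of one matrix. This contradicts the irreducibility of $\pi_1'$.

So $\theta(Q)=g'Q'h'$. Put $G=g\otimes g'$. The same comparison now shows that $G^{-1}RG$ is a scalar multiple of $R'$ on $V\otimes V$. Both have trace $1-N\neq0$ there, so the scalar is one. Hence $G^{-1}RG=R'$ on all of $\C^N\otimes\C^N$. After permuting the rows and columns of $H$, we get
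$$H_{ia}H_{1a}H_{i1}H_{11}=H'_{ia}H'_{1a}H'_{i1}H'_{11}\quad\text{for all }i,a.$$
Thus $H$ and $H'$ differ only by signs of rows and columns.
\end{proof}

Together with Corollary~\ref{C.factor}, this proves Result~\ref{res.1}.

\begin{cor}\label{C.out}
The factor $\tM$ has trivial fundamental group and finite outer automorphism group.
\end{cor}
\begin{proof}
The first claim is Theorem~\ref{T.main} for $H'=H$. By its proof, every automorphism is, up to an inner one, an automorphism permuting the finite set of all $P_{ij}$ and $Q_{ab}$. This set generates $M$. If $\theta$ is trivial on $M$, then $\theta(s)s$ commutes with $M$, so $\theta(s)=\pm s$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec.conclusion}

Our proof applies to all real Hadamard matrices of size at least $8$ whose subfactors have Temperley--Lieb standard invariant. It does not cover arbitrary sizes divisible by $8$. For the Walsh matrices, for instance, finite index subalgebras of $A$ and $B$ commute, so Proposition~\ref{P.Z} fails.

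\begin{quest}
Does Result~\ref{res.1} hold for all Hadamard matrices of size at least $8$?
\end{quest}

We have compared these quantum groups only with each other.

\begin{quest}
For $N\equiv4\pmod8$, $N\ge12$, is the dual of $\Aut^+H$ W*-superrigid in the sense of \cite{DV}?
\end{quest}

Finally, Gromada \cite[Section~7]{Gro} asked when a quantum isomorphism of Hadamard matrices can be realized in finite dimension. By comultiplication, such a realization embeds one of our factors with finite index into a matrix algebra over the other. We have classified only the embeddings of index one.

\begin{quest}
Suppose that there is a non-zero finite bimodule between $L^\infty(\Aut^+H)$ and $L^\infty(\Aut^+H')$, with $H$ and $H'$ as in Result~\ref{res.1}. Is there a finite-dimensional quantum isomorphism from $H'$ to $H$ or to $H\T$?
\end{quest}

\end{document}
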